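\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[Far tails of stationary Burgers turbulence]{Far tails of stationary Burgers
turbulence and large deviations in the zero viscosity limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
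We find the logarithmic asymptotics of the far tails of the stationary solution to the
randomly forced viscous Burgers equation on a torus of any dimension. In dimension one the
right and left tails of the velocity gradient decay like $\exp(-\kappa_+a^3)$ and
$\exp(-\kappa_-(2\nu a)^{3/2})$, as predicted by the instanton method. The constant $\kappa_+$
is explicit, and so is $\kappa_-$ when the first Fourier mode dominates the force. The proof
rests on a large deviation principle for the stationary measure when the viscosity and the noise
vanish together.
\end{abstract}
\maketitle

\section{Introduction}\label{s1}

Velocity gradients in a turbulent fluid are far from Gaussian, and their largest values occur in
thin layers whose width is set by the viscosity. Two asymptotic questions can be asked about them.
One can prescribe the size of a fluctuation and send the viscosity to zero. One can also leave the
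fluid and the force unchanged, and ask how unlikely a fluctuation becomes as its size grows. The
second question, that of the far tails, is treated in physics by the instanton method, a formal
saddle point evaluation of a path integral. The standard test case for this method is the Burgers
equation.

We consider potential solutions $u=\nabla\psi$ of
\begin{equation}\label{burgers}
du+(u\cdot\nabla)u\,dt=\nu\Delta u\,dt+\sqrt\e\,d\nabla W,
\qquad x\in\TT^d=(\RR/2\pi\ZZ)^d,
\end{equation}
where $\nu\in(0,1]$ is the viscosity and $W$ is a Wiener process which is smooth and statistically
homogeneous in space. Let $u$ be the stationary solution for $\e=1$, and let $d=1$ for the moment.
Polyakov \cite{Po} and Gurarie and Migdal \cite{GM} predicted that $\log\PP(u_x>a)$ is of order
$-a^3$ for large $a$; see \cite{EKMS1,EV} for the inviscid equation. Balkovsky, Falkovich,
Kolokolov and Lebedev \cite{BFKL} predicted that $\log\PP(u_x<-a)$ is of order $-(\nu a)^{3/2}$.
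Simulations by Gotoh \cite{Go} gave an exponent smaller than $3/2$. Numerical work on the instanton
equations \cite{ChS,GGSV} later attributed the discrepancy to a slow approach to the asymptotic
regime. We refer to \cite{BK} for a survey.

Our purpose is to prove both predictions, with sharp constants and in every dimension
(Theorem \ref{tails}). For $d=1$ the result reads
\begin{align}
\PP(u_x>a)&=\exp\Big(-\Big(\frac{2}{3B}+o(1)\Big)a^3\Big)&&\text{as }a\to\infty,\label{i1}\\
\PP(u_x<-a)&=\nu\,\exp\Big(-\big(\kappa_-+o(1)\big)(2\nu a)^{3/2}\Big)&&\text{as }\nu a\to\infty,
\label{i2}
\end{align}
uniformly in $\nu\in(0,1]$. Here $B$ is the variance per unit time of the gradient of the force,
and $\kappa_-$ is the least cost of a control which creates, in the inviscid equation, a shock
with jump $2$. No non-degeneracy is required of the force. When its first Fourier mode dominates, we
solve the control problem and find that $\kappa_-$ depends only on the rate of energy injection
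(Theorem \ref{constants}). For example, if $W=b(\beta\cos x+\tilde\beta\sin x)$ with independent
Brownian motions $\beta,\tilde\beta$, then for each fixed $\nu$
\[
\log\PP(u_x<-a)\sim-\frac{8\sqrt2}{9\pi b^2}\,(\nu a)^{3/2},\qquad a\to\infty .
\]

The rigorous theory of \eqref{burgers} is well developed in other directions. The stationary
measure and its inviscid limit are studied in \cite{Si,EKMS2,GIKP}. Boritchev \cite{Bo1,Bo2} and
Boritchev and Kuksin \cite{BoK} determine the order in $\nu$ of the moments of the derivatives of
$u$. These are the closest results that we know. Their constants depend on the order of the moment
in an unspecified way, so they do not determine the tails. Large deviations on a finite time
interval are proved in \cite{DWZZ} for inviscid conservation laws, and in \cite{Ma} for a vanishing
viscosity and a conservative noise. For stationary measures at a fixed viscosity and a small noise,
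see \cite{FW,BC}. To our knowledge neither \eqref{i1} nor \eqref{i2} had been proved, and we have
not seen the value of $\kappa_-$ in the physics literature.

The method comes from Bessaih and Millet \cite{BM}, who let the viscosity and the noise vanish
together in the 2D Navier--Stokes equations on a finite time interval (see also \cite{BL}). They
shift the noise by a control, estimate the controlled equation uniformly in the viscosity, pass to
the limit by compactness, and identify the limit through uniqueness for the controlled inviscid
equation. Their scheme applies to far tails because of a scaling: if $u$ solves \eqref{burgers} with
parameters $(\nu,1)$, then $\lambda^{-1}u(t/\lambda)$ solves it with parameters
$(\nu/\lambda,\lambda^{-3})$. A large fluctuation at fixed viscosity is thus a fluctuation of order
one for a small viscosity and a small noise. Since our noise is additive, the convergence holds path
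by path, and Schilder's theorem replaces the variational representation used in \cite{BM}.

Two further ingredients are needed. First, we work with stationary measures, an extension which is
left open in \cite{BM}. For the Burgers equation it is made possible by a one-sided estimate of
Oleinik--Kruzhkov type, which does not depend on the initial condition. Second, the event in
\eqref{i2} takes place inside a viscous layer, and a large deviation principle in $L^p$ does not
detect it. We show that the size of $-\nu\dv u$ is governed by the radius of the smallest ball
containing the velocities which meet at a shock. The role of this ball in the zero viscosity limit
was discovered by Bogaevsky \cite{Bog}; see also \cite{KS}.

Our results concern tail probabilities on the torus, with exponents identified to leading order. We
do not treat densities, the whole space, or the power law with exponent $-7/2$ which is expected for
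moderately large negative gradients \cite{EKMS1,EV}.

Section \ref{s2} introduces the model and proves the one-sided estimate. Section \ref{s3} is devoted
to the controlled inviscid equation and computes the constants. Section \ref{s4} contains bounds at
the viscous scale. The large deviation principle and the tail asymptotics are stated and proved in
Section \ref{s5}. Classical facts are recalled in the Appendix.

\section{Description of the model}\label{s2}

\subsection{Notation}
Functions on $\TT^d$ are identified with periodic functions on $\RR^d$. We write $\psi_e$ for the
derivative along a unit vector $e$, and $\|\psi\|_{C^j}$ for the largest supremum norm of a derivative
of order at most $j$ along unit vectors. Let $\osc\psi=\max\psi-\min\psi$, and let $\Lip\psi$ be the
Lipschitz constant. The semiconcavity constant of a continuous function is
\[
\Lambda(\psi)=\sup_{x,\;z\ne0}\frac{\psi(x+z)+\psi(x-z)-2\psi(x)}{|z|^2}\in[0,\infty].
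\]
For smooth $\psi$ it equals $\max_x\sigma_{\max}(\nabla^2\psi(x))$, where $\sigma_{\max}$ denotes the
largest eigenvalue. If $\Lambda(\psi)<\infty$, let $\partial^+\psi(x)$ be the superdifferential of
$\psi$ at $x$, and set
\[
r(\psi)=\max_{x}\ \min_{c\in\RR^d}\ \max_{p\in\partial^+\psi(x)}|p-c| .
\]
For $d=1$, $r(\psi)$ is half of the largest jump of $\psi_x$. We shall often use (see Section \ref{A1})
\begin{equation}\label{basic}
r(\psi)\le\Lip\psi,\qquad \osc\psi+\Lip\psi\le C\Lambda(\psi).
\end{equation}
Constants $C$ depend only on $d$ and on the law of $W$. Constants $C_M$ may also depend on $M$.

\subsection{The random force and the assumptions}
Let $k$ range over a set containing one element of each pair $\{k,-k\}\subset\ZZ^d\setminus\{0\}$;
for $d=1$ we take $k\ge1$. Let $\beta_k,\tilde\beta_k$ be independent two-sided standard Brownian
motions vanishing at time $0$, and
\[
W(t,x)=\sum_k b_k\big(\beta_k(t)\cos k\cdot x+\tilde\beta_k(t)\sin k\cdot x\big).
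\]
The following condition is assumed throughout.

\smallskip
\noindent\textbf{Condition (C1):} {\it The numbers $b_k\ge0$ are not all zero, and
$\sum_k|k|^jb_k<\infty$ for every $j$.}
\smallskip

\noindent The next one is used only to compute the constant of the left tail.

\smallskip
\noindent\textbf{Condition (C2):} {\it $d=1$ and $\sum_{k\ge2}k^6b_k^2\le 3\pi^{-2}\,b_1^2$.}
\smallskip

\noindent Put
\[
B_0=\sum_k|k|^2b_k^2,\qquad B=\max_{|e|=1}\sum_k(k\cdot e)^4b_k^2 .
\]
The reproducing kernel space $H_0$ of the noise consists of the functions
$f=\sum_{b_k>0}b_k(f_k\cos k\cdot x+\tilde f_k\sin k\cdot x)$ such that
$|f|_0^2=\sum(f_k^2+\tilde f_k^2)<\infty$. It embeds compactly in every $C^j(\TT^d)$, and
$\|f_{ee}\|_\infty\le\sqrt B\,|f|_0$ by the Cauchy--Schwarz inequality. For a control
$f\in L^2(\RR;H_0)$ we set
\[
J(f)=\frac12\int_\RR|f(t)|_0^2\,dt,\qquad S_M=\{f:\ J(f)\le M\}.
\]
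The set $S_M$ is weakly sequentially compact.

\subsection{Well posedness and a priori estimates}
Let $\Phi$ be a continuous path in $C^\infty(\TT^d)$ and $\nu\in[0,1]$. We say that $\psi$ is a
solution {\it driven by} $\Phi$ if $\phi=\psi-\Phi$ satisfies
\begin{equation}\label{HJ}
\partial_t\phi+\tfrac12|\nabla\phi+\nabla\Phi|^2=\nu\Delta(\phi+\Phi).
\end{equation}
Only the time increments of $\Phi$ matter. For $\Phi=\sqrt\e\,W$, the field $u=\nabla\psi$ solves
\eqref{burgers}.

If $\nu>0$, the function $e^{-\phi/2\nu}$ solves a linear parabolic equation. Hence continuous
initial data yield a unique solution, and after the initial time $\phi$ is $C^1$ in time with values
in $C^\infty(\TT^d)$. If $\nu=0$, solutions are understood in the viscosity sense (Section \ref{A2}).
In both cases the comparison principle shows that two solutions with the same $\nu$ and $\Phi$ satisfy
\begin{equation}\label{comp}
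\min(\psi-\psi')(s)\le(\psi-\psi')(t,x)\le\max(\psi-\psi')(s),\qquad s\le t .
\end{equation}
In particular, $\osc(\psi-\psi')$ is nonincreasing in time.

We shall estimate solutions whose driving path is close to the primitive of a control:
\begin{equation}\label{path}
\Phi(t)=\int_0^tf(s)\,ds+\Xi(t),\qquad f\in S_M,\qquad \sup_t\|\Xi(t)\|_{C^5}\le\eta\le\tfrac12 .
\end{equation}
The supremum is taken over the time interval under consideration.

\begin{proposition}\label{oneside}
Let $0<\nu\le1$, and let $\psi$ be a solution on $[t_0,t_1]$, with arbitrary initial data, driven by a
path \eqref{path}. Set $m(t)=\Lambda(\psi(t)-\Xi(t))$. Then, for $t_0+1\le s\le t\le t_1$,
\begin{align}
m(t)&\le C_M,\label{m1}\\
\int_s^tm^4&\le C_M\big(1+\eta(t-s)\big),\label{m2}\\
m(t)^3&\le m(s)^3+\frac{3B}{4(1-\eta)}\int_s^t|f|_0^2+C_M\,\eta\,(t-s).\label{m3}
\end{align}
If $\eta=0$ and $\psi(t_0)=0$, then \eqref{m3} also holds with $s=t_0$.
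\end{proposition}

\begin{proof}
The function $\chi=\psi-\Xi$ is locally absolutely continuous on $(t_0,t_1]$ with values in $C^2$, and
$\partial_t\chi=-\frac12|\nabla\psi|^2+\nu\Delta\psi+f$. Therefore
\[
\partial_t\chi_{ee}=-|\nabla\psi_e|^2-\nabla\psi\cdot\nabla\psi_{ee}+\nu\Delta\psi_{ee}+f_{ee}.
\]
For almost every $t$, $m'(t)$ is the value of this expression at a pair $(x,e)$ which maximizes
$\chi_{ee}(t,x)$. There $\nabla\chi_{ee}=0$, $\Delta\chi_{ee}\le0$ and
$|\nabla\psi_e|^2\ge\psi_{ee}^2\ge m^2-2\eta m$. Moreover $|\nabla\psi|\le C(m+\eta)$ by \eqref{basic}.
Thus $m'\le-m^2+C\eta(1+m)+\sqrt B|f|_0$, and Young's inequality gives
\begin{equation}\label{ricc}
m'\le-(1-\eta)m^2+C\eta+\sqrt B\,|f|_0 .
\end{equation}
On $(t-1,t]$ the function $y(s)=m(s)-\int_{t-1}^s(C\eta+\sqrt B|f|_0)$ satisfies
$y'\le-\frac12y_+^2$. Hence $y(t)\le2$, which proves \eqref{m1}. Multiplying \eqref{ricc} by $m^2$ and
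using \eqref{m1}, we get
\[
\tfrac13(m^3)'\le-(1-\eta)m^4+\sqrt B\,m^2|f|_0+C_M\eta .
\]
The sum of the first two terms on the right is at most $-\frac14m^4+B|f|_0^2$, which gives \eqref{m2}.
It is also at most $B|f|_0^2/(4(1-\eta))$, which gives \eqref{m3}. When $\eta=0$, the bound
\eqref{m1} is not needed for this last step, and the final assertion follows.
\end{proof}

The next result is known \cite{Si,GIKP,Bo2}. We include the short proof, which covers degenerate
forces.

\begin{proposition}\label{stat}
For $0<\nu\le1$ and $\e>0$ there is a solution $\psi^{\nu,\e}$ driven by $\sqrt\e\,W$ on the whole time
axis, unique up to an additive constant. The field $u^{\nu,\e}=\nabla\psi^{\nu,\e}$ is stationary in
time and space, and the law of $u^{\nu,\e}(0)$ is the only stationary measure of \eqref{burgers} among
gradient fields. Furthermore, for $\lambda\ge1$,
\begin{equation}\label{scaling}
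\lambda^{-1}u^{\nu,1}(0)\quad\text{has the same law as}\quad u^{\nu/\lambda,\,\lambda^{-3}}(0).
\end{equation}
\end{proposition}

\begin{proof}
Fix $\ell\ge2$. Almost surely there are intervals $[s,s+\ell]$, arbitrarily far in the past, on which
$\sqrt\e\,\|W(t)-W(s)\|_{C^5}\le1/\ell$. Take two solutions defined from time $s$ on, and apply
\eqref{m2} to both with $f=0$. At some time in $[s+1,s+\ell]$ both have oscillation at most
$C\ell^{-1/4}$. By \eqref{comp}, their difference obeys a bound of the same form at all later times.

It follows that solutions started at time $-T$ converge modulo constants as $T\to\infty$, uniformly in
the initial data. This gives existence and both uniqueness statements. Stationarity is inherited from
the increments of $W$. Finally, $\lambda^{-1}\psi^{\nu,1}(t/\lambda)$ is a solution with viscosity
$\nu/\lambda$ driven by $\lambda^{-1}W(t/\lambda)$, and this path has the law of $\lambda^{-3/2}W$.
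\end{proof}

\section{The controlled inviscid problem}\label{s3}

In this section $\nu=0$ and $\Phi(t)=\int_0^tf$, so that the equation is
\begin{equation}\label{inv}
\partial_t\psi+\tfrac12|\nabla\psi|^2=f .
\end{equation}
Let $\psi^{f,T}$ be its solution with $\psi^{f,T}(-T)=0$.

\begin{theorem}\label{entire}
Let $f\in L^2(\RR;H_0)$. As $T\to\infty$, the functions $\psi^{f,T}-\psi^{f,T}(0,0)$ converge locally
uniformly to a solution $\psi^f$ of \eqref{inv} on $\RR\times\TT^d$, and
\begin{equation}\label{invbound}
\Lambda(\psi^f(t))^3\le\frac{3B}4\int_{-\infty}^t|f|_0^2 .
\end{equation}
\end{theorem}

\begin{proof}
The function $\psi^{f,T}$ is the limit as $\nu\to0$ of the viscous solutions with the same data. By the
last assertion of Proposition \ref{oneside} and the lower semicontinuity of $\Lambda$, it satisfies
\eqref{invbound}. For $T'>T$, \eqref{comp} shows that the two normalized solutions differ, after time
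$-T$, by at most $\osc\psi^{f,T'}(-T)\le C(\int_{-\infty}^{-T}|f|_0^2)^{1/3}$. This tends to $0$ as
$T\to\infty$.
\end{proof}

Define the quasi-potential by
\[
V(\psi)=\inf\{J(f):\ \nabla\psi^f(0)=\nabla\psi\},\qquad\inf\emptyset=\infty .
\]
For a vector field $u$ we put $V(u)=V(\psi)$ if $u=\nabla\psi$, and $V(u)=\infty$ if $u$ is not a
gradient. If $\psi$ solves \eqref{inv}, then $\lambda\psi(\lambda t)$ solves it with the control
$\lambda^2f(\lambda t)$. Hence
\begin{equation}\label{homog}
V(\lambda\psi)=\lambda^3V(\psi),\qquad\lambda>0 .
\end{equation}
The constants which govern the tails are
\[
\kappa_0=\inf_{\Lip\psi\ge1}V(\psi),\qquad
\kappa_+=\inf_{\Lambda(\psi)\ge1}V(\psi),\qquad
\kappa_-=\inf_{r(\psi)\ge1}V(\psi).
\]
By \eqref{homog}, they do not change if the constraints are replaced by strict inequalities.

\begin{theorem}\label{constants}
One has $\kappa_+=\dfrac2{3B}$ and $0<\kappa_0\le\kappa_-<\infty$. If $d=1$, then
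\begin{equation}\label{kminus}
\kappa_-\ge\frac4{9\pi B_0},
\end{equation}
and equality holds under Condition {\bf (C2)}.
\end{theorem}

\begin{proof}
By \eqref{invbound}, $V\ge\frac2{3B}\Lambda^3$. Hence $\kappa_+\ge\frac2{3B}$, and
$0<\kappa_0\le\kappa_-$ by \eqref{basic}.

\smallskip
{\bf Step 1:} (The value of $\kappa_+$.) Let $e$ attain the maximum which defines $B$, and set
\[
G(x)=\sum_kb_k^2(k\cdot e)^2(1-\cos k\cdot x)\ge0 .
\]
After subtraction of its mean, $G$ belongs to $H_0$ and has squared norm $B$. For a unit vector $e'$ we
have $\sum b_k^2(k\cdot e)^2(k\cdot e')^2\le B$. The Cauchy--Schwarz inequality and
$\sin^2\le2(1-\cos)$ therefore give $|\nabla G|^2\le2BG$.

On $[-T,0]$ let $\alpha(t)=(1-t)^{-1}-(1+T)^{-1}$ and $f=B^{-1}(\alpha'+\alpha^2)G$. The spatial mean of
$f$ only adds a function of time to the solution, so we may keep it in \eqref{inv} and ignore it in the
cost. Since $0\le\alpha'+\alpha^2\le2(1-t)^{-2}$, the cost is at most $\frac2{3B}$.

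The function $\alpha G/B$ is a classical subsolution of \eqref{inv} which vanishes at time $-T$. Thus
$\psi=\psi^{f,T}$ satisfies $\psi(0,\cdot)\ge\alpha(0)G/B$. The constant curve $\gamma=0$ in the
Lax--Oleinik formula \eqref{LO} gives $\psi(0,0)\le0$. As $G(se)\sim Bs^2/2$ for $s\to0$, we obtain
$\Lambda(\psi(0))\ge\alpha(0)=T/(1+T)$. Letting $T\to\infty$ and using \eqref{homog}, we get
$\kappa_+\le\frac2{3B}$.

\smallskip
{\bf Step 2:} (The bound \eqref{kminus}.) Let $d=1$ and
\[
\Sigma(x)=\sum_kk^2b_k^2\sin^2kx,\qquad\text{so that}\qquad\int_0^\pi\Sigma=\frac\pi2B_0 .
\]
Suppose that $\psi^f_x(0,\cdot)$ has a jump of size at least $2$ at $x_0$, and let $T>\pi$. By
Section \ref{A2} there are minimizers $\gamma_1,\gamma_2$ on $[-T,0]$ which end at $x_0$, with
$\dot\gamma_1(0)-\dot\gamma_2(0)\ge2$. On $(-T,0)$ the curve $\gamma_2$ meets neither $\gamma_1$ nor
$\gamma_1+2\pi$. Hence $\rho=\gamma_2-\gamma_1$ takes values in $[0,2\pi]$.

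Put $v=-\dot\rho$. Then $v(0)\ge2$, and $v\le2\pi/T$ at some time. Let $t_0$ be the last time at which
$v=2\pi/T$. On $[t_0,0]$ the function $\rho$ decreases, and
\[
|\dot v|=|f_x(t,\gamma_2)-f_x(t,\gamma_1)|\le2\,\Sigma(\rho/2)^{1/2}|f|_0 .
\]
Integrating $(v^{3/2})'=\frac32v^{1/2}\dot v$ and changing variables from $t$ to $\rho$, we find
\[
2^{3/2}-\Big(\frac{2\pi}T\Big)^{3/2}
\le\frac32\Big(\int_{t_0}^04\Sigma(\rho/2)\,v\,dt\Big)^{1/2}\big(2J(f)\big)^{1/2}
\le\frac32\big(8\pi B_0J(f)\big)^{1/2}.
\]
Letting $T\to\infty$ gives $J(f)\ge4/(9\pi B_0)$.

\smallskip
{\bf Step 3:} (A nearly optimal control.) Assume {\bf (C2)}. Then $b_1>0$, so $\Sigma>0$ on $(0,\pi)$.
Fix $x_1\in(0,\pi)$ and set
\[
A=\int_0^{x_1}\Sigma,\qquad v(x)=\Big(\frac1A\int_x^{x_1}\Sigma\Big)^{2/3},\qquad
T=\int_0^{x_1}\frac{dx}{v(x)}<\infty .
\]
Define $X:[-T,0]\to[0,x_1]$ by $\int_0^{X(t)}dx/v=-t$. Then $\dot X=-v(X)$, so that $\dot X(-T)=0$,
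$X(0)=0$ and $\dot X(0)=-1$. Also $\ddot X=-g\,\Sigma(X)$, where $g=\frac2{3A}v(X)^{1/2}$. Take
\[
f(t,x)=g(t)\sum_kk\,b_k^2\sin(kX(t))\cos kx\quad\text{on }[-T,0],
\]
and $f=0$ at other times. We have $f_x(t,X)=\ddot X$ and $|f|_0^2=g^2\Sigma(X)$. Therefore
\begin{equation}\label{cost}
J(f)=\frac2{9A^2}\int_{-T}^0\Sigma(X)\,v(X)\,dt=\frac2{9A}.
\end{equation}

We claim that $X$ minimizes $\mathcal S(\gamma)=\int_{-T}^0(\frac12\dot\gamma^2+f(t,\gamma))\,dt$ among
all curves with $\gamma(0)=0$. The proof uses convexity in the variable $\gamma^2$, a device due to
D\'iaz and Sa\'a \cite{DS}. Since $f$ is even and periodic in $x$, we may replace $\gamma$ by its
distance to $2\pi\ZZ$ and assume that $0\le\gamma\le\pi$. Let
\[
j(y)=\frac{\sin y-y\cos y}{y^3}=\int_0^1s^2\,\frac{\sin sy}{sy}\,ds .
\]
Then $|j|\le1/3$, and $j\ge j(\pi)=\pi^{-2}$ on $[0,\pi]$. Using $|\sin kX|\le k\sin X$ and
{\bf (C2)}, we get for $0<x\le\pi$
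\[
\partial_x\Big(\frac{f_x}x\Big)=g\,x\sum_kk^5b_k^2\sin(kX)\,j(kx)
\ge g\,x\sin X\Big(\frac{b_1^2}{\pi^2}-\frac13\sum_{k\ge2}k^6b_k^2\Big)\ge0 .
\]
So $s\mapsto f(t,\sqrt s)$ is convex on $[0,\pi^2]$. For $t<0$ this yields
\[
f(t,\gamma)\ge f(t,X)+\frac{\ddot X}{2X}(\gamma^2-X^2).
\]
Hence $2(\mathcal S(\gamma)-\mathcal S(X))\ge Q(\gamma)-Q(X)$, where
\[
Q(\gamma)=\int_{-T}^0\Big(\dot\gamma^2+\frac{\ddot X}X\gamma^2\Big)dt
=\int_{-T}^0\Big(\dot\gamma-\frac{\dot X}X\gamma\Big)^2dt .
\]
The boundary terms in this integration by parts vanish, because $\dot X(-T)=0$, while
$\gamma(t)^2=o(|t|)$ and $X(t)\sim|t|$ as $t\to0$. Thus $Q(\gamma)\ge0=Q(X)$, and the claim is proved.

By symmetry, $-X$ is also a minimizer. The final velocities $\pm1$ belong to the superdifferential of
$\psi^f(0,\cdot)$ at $0$, so $r(\psi^f(0))\ge1$. Letting $x_1\to\pi$ in \eqref{cost} gives
$\kappa_-\le4/(9\pi B_0)$.

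\smallskip
{\bf Step 4:} (Finiteness of $\kappa_-$.) In the general case choose $k$ with $b_k>0$. Let
$(\bar\psi,\bar f)$ be given by Step 3 for a one-dimensional force with only the first mode. Then
$|k|^{-2}\bar\psi(t,k\cdot x)$ solves \eqref{inv} with the control $|k|^{-2}\bar f(t,k\cdot x)$. This
control has finite cost, and the solution has $r>0$ at time $0$. We conclude by \eqref{homog}.
\end{proof}

\section{A priori bounds at the viscous scale}\label{s4}

Let $\nu>0$. To look at a solution near a point $(t_*,x_*)$, put $\Phi_*=\Phi-\Phi(t_*)$ and
\begin{equation}\label{zoom}
\begin{aligned}
\theta(s,y)&=\nu^{-1}\big[(\psi-\Phi_*)(t_*+\nu s,\,x_*+\nu y)-\psi(t_*,x_*)\big],\\
w(s,y)&=(\nabla\Phi_*)(t_*+\nu s,\,x_*+\nu y).
\end{aligned}
\end{equation}
Equation \eqref{HJ} becomes
\begin{equation}\label{zoomeq}
\partial_s\theta-\Delta\theta=F,\qquad F=-\tfrac12|\nabla\theta+w|^2+\dv w .
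\end{equation}

\begin{proposition}\label{deriv}
Let $0<\nu\le1$, and let $\psi$ be a solution on $[-3,1]$ driven by a path \eqref{path}. Then
\[
\nu^{i-1}\|\nabla^i\psi(t)\|_\infty\le C_M,\qquad1\le i\le4,\quad t\in[-1,1].
\]
\end{proposition}

\begin{proof}
Use \eqref{zoom} with $t_*=t$. For $s\in[-1,0]$, the field $\nabla\theta$ is bounded by \eqref{m1} and
\eqref{basic}, and $w$ is bounded in $C^4(\RR^d)$. For
$\sigma\in\{0,\frac12,1,\dots,\frac52\}$ and $0<s\le1$, the heat semigroup satisfies
\[
\|\nabla e^{s\Delta}F\|_{C^{\sigma+1/2}}\le Cs^{-3/4}\|F\|_{C^\sigma}.
\]
Suppose that $\nabla\theta$ is bounded in $C^\sigma$ on $[s_0,0]$. Then so is $F$, and Duhamel's formula
bounds $\nabla\theta$ in $C^{\sigma+1/2}$ on $[s_0+\frac16,0]$. Starting from $s_0=-1$, six such steps
bound $\nabla\theta(0)$ in $C^3$. This is the assertion.
\end{proof}

The next bound is attained by the standing shock $\theta_y=-r\tanh(ry/2)$.

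\begin{proposition}\label{liouville}
Let $\theta$ be a classical solution of $\partial_s\theta+\frac12|\nabla\theta|^2=\Delta\theta$ on
$(-\infty,0]\times\RR^d$. If $|\nabla\theta-c|\le r$ everywhere for some $c\in\RR^d$, then
$-\Delta\theta(0,0)\le r^2/2$.
\end{proposition}

\begin{proof}
Replacing $\theta$ by $\theta(s,y+cs)-c\cdot y-\frac12|c|^2s$, we may assume that $c=0$. The function
$Z=e^{-\theta/2}$ is a positive solution of the heat equation, with at most exponential growth in $y$.
For every $K>0$, $Z(0,\cdot)$ is therefore the convolution of $Z(-K,\cdot)$ with the heat kernel at time
$K$.

Let $\langle\cdot\rangle$ denote the mean for the probability density proportional to
$\exp(-|z|^2/4K-\theta(-K,z)/2)$, and let $q^2=\langle|z|^2\rangle/K^2$. Differentiating the kernel, we
find at $(0,0)$
\[
-\Delta\theta=2\frac{\Delta Z}Z-2\frac{|\nabla Z|^2}{Z^2}\le2\frac{\Delta Z}{Z}
=\frac{q^2}2-\frac dK .
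\]
An integration by parts gives $\langle z\cdot(z/K+\nabla\theta(-K,z))\rangle=2d$. Hence
$q^2\le2d/K+rq$, and $\limsup_{K\to\infty}q\le r$.
\end{proof}

\section{Large deviations}\label{s5}

Fix $p\in[1,\infty)$ and let $\mathcal X=L^p(\TT^d;\RR^d)$.

\begin{theorem}\label{LDP}
The sets $\{V\le M\}$ are compact in $\mathcal X$. For every closed set $F$ and every open set $O$ of
$\mathcal X$,
\begin{align*}
\limsup_{\nu,\e\to0}\ \e\log\PP\big(u^{\nu,\e}(0)\in F\big)&\le-\inf_FV,\\
\liminf_{\nu,\e\to0}\ \e\log\PP\big(u^{\nu,\e}(0)\in O\big)&\ge-\inf_OV .
\end{align*}
No relation between $\nu$ and $\e$ is required.
\end{theorem}

We now state the main result. In it and in its corollary, $u=u^{\nu,1}(0)$ is a sample of the stationary
measure for a noise of unit intensity, and $x\in\TT^d$ is arbitrary.

\begin{theorem}\label{tails}
As $\lambda\to\infty$, with all terms $o(1)$ uniform in $\nu\in(0,1]$,
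\begin{align}
\PP\big(|u(x)|>\lambda\big)&=e^{-(\kappa_0+o(1))\lambda^3},\label{t1}\\
\PP\big(\sigma_{\max}(\nabla u(x))>\lambda\big)&=e^{-(\frac2{3B}+o(1))\lambda^3},\label{t2}
\end{align}
and
\begin{equation}\label{t3}
\nu^d\,e^{-(\kappa_-+o(1))\lambda^3}\le\PP\Big(\dv u(x)<-\frac{\lambda^2}{2\nu}\Big)
\le\nu\,e^{-(\kappa_-+o(1))\lambda^3}.
\end{equation}
\end{theorem}

For $d=1$, \eqref{t2} and \eqref{t3} are \eqref{i1} and \eqref{i2}. Let $\mathcal I$ be the set of
instantons, that is, of fields $\nabla\psi$ with $r(\psi)\ge1$ and $V(\psi)=\kappa_-$.

\begin{corollary}\label{cor}
{\rm (i)} The set $\mathcal I$ is not empty. For fixed $\nu$ and $\delta>0$,
\[
\PP\Big(\dist_{\mathcal X}(u/\lambda,\mathcal I)\ge\delta\ \Big|\ \dv u(x)<-\frac{\lambda^2}{2\nu}\Big)
\to0\qquad\text{as }\lambda\to\infty .
\]
{\rm (ii)} If $d=1$, then as $n\to\infty$, uniformly in $\nu\in(0,1]$,
\[
\big(\nu^{n-1}\,\EE|u_x(x)|^n\big)^{1/n}\sim\frac12\Big(\frac{2n}{3e\kappa_-}\Big)^{2/3}.
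\]
\end{corollary}

The proofs rely on a convergence result for the controlled equation and on a compactness result.

\begin{definition}
An {\it $M$-sequence} consists of viscosities $\nu_n\to0$, times $T_n\to\infty$, controls $f_n\in S_M$
converging weakly to some $f$, and solutions $\psi_n$ on $[-T_n,1]$ with viscosity $\nu_n>0$. We require
that $\psi_n$ be driven by $\Phi_n(t)=\int_0^tf_n+\Xi_n(t)$, where
$\eta_n=\sup_{[-T_n,1]}\|\Xi_n\|_{C^5}\to0$. The data $\psi_n(-T_n)$ are arbitrary, and we normalize by
$\psi_n(0,0)=0$.
\end{definition}

\begin{proposition}\label{conv}
For an $M$-sequence, set $D_n(t)=\max_x(-\nu_n\Delta\psi_n(t,x))$.
\begin{enumerate}
\item[(a)] $\psi_n\to\psi^f$ locally uniformly on $(-\infty,1]\times\TT^d$. Moreover
$\nabla\psi_n(0)\to\nabla\psi^f(0)$ almost everywhere and in $\mathcal X$.
\item[(b)] $\limsup_n\Lambda(\psi_n(0))^3\le\frac32BM$.
\item[(c)] $\limsup_nD_n(0)\le\frac12\,r(\psi^f(0))^2$.
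\item[(d)] If all $f_n$ vanish for $t>0$, then for every $\tau\in(0,1]$
\[
\liminf_n\frac1\tau\int_0^\tau D_n(t)\,dt\ge\tfrac12\,r(\psi^f(0))^2-C_M\tau .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
{\bf Step 1:} (Compactness.) The paths $\int_0^tf_n$ are equicontinuous in $H_0$ and converge weakly for
each $t$. Since $H_0$ embeds compactly in $C^5$, $\Phi_n\to\int_0^tf$ in $C^5$, locally uniformly in $t$.

By \eqref{m1}, $\Lambda(\psi_n(t))\le C_M$ for $t\ge-T_n+1$ and large $n$. On a compact time interval,
$\phi_n=\psi_n-\Phi_n$ is thus uniformly Lipschitz in $x$, and $(\partial_t-\nu_n\Delta)\phi_n$ is
uniformly bounded. Duhamel's formula shows that the $\phi_n$ are uniformly H\"older continuous in $t$.
Hence every subsequence of $(\psi_n)$ has a further subsequence which converges locally uniformly to some
$\bar\psi$. By the stability of viscosity solutions, $\bar\psi$ solves \eqref{inv}.

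\smallskip
{\bf Step 2:} (Identification of the limit.) Fix $\ell\ge1$ and let $m_n=\Lambda(\psi_n-\Xi_n)$. By
\eqref{m2}, for large $n$ there is $s_n\in[-2\ell,-\ell]$ with $m_n(s_n)\le C_M\ell^{-1/4}$. Consequently
$\osc\bar\psi(s)\le C_M\ell^{-1/4}$ for some $s\le-\ell$. By \eqref{invbound},
$\osc\psi^f(s)\le C(\int_{-\infty}^{-\ell}|f|_0^2)^{1/3}$.

Both $\bar\psi$ and $\psi^f$ vanish at $(0,0)$. So \eqref{comp} bounds $|\bar\psi-\psi^f|$ after time
$-\ell$ by the sum of these two quantities. Letting $\ell\to\infty$ gives $\bar\psi=\psi^f$. The
convergence of the gradients follows from Section \ref{A1}, and (a) is proved. Next, \eqref{m3} on
$[s_n,0]$ yields
\[
\limsup_nm_n(0)^3\le C_M\ell^{-3/4}+\tfrac32BM ,
\]
and (b) follows.

\smallskip
{\bf Step 3:} (Upper bound in the viscous layer.) Let $x_n$ attain the maximum $D_n(0)$. After passing to
a subsequence along which $D_n(0)$ tends to its upper limit, we may assume that $x_n\to x_0$. Define
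$\theta_n,w_n$ by \eqref{zoom} at the point $(0,x_n)$, so that $D_n(0)=-\Delta\theta_n(0,0)$.

For each $K$ we have $w_n\to0$ in $C^4(\RR^d)$, uniformly for $s\in[-K,0]$. Proposition \ref{deriv} bounds
$\nabla\theta_n$ in $C^3$ on this interval. Then \eqref{zoomeq} bounds $\partial_s\theta_n$ in $C^2$. Along
a subsequence, $\theta_n$ and its spatial derivatives of order at most two converge locally uniformly on
$(-\infty,0]\times\RR^d$. The limit $\theta$ is a classical solution of
$\partial_s\theta+\frac12|\nabla\theta|^2=\Delta\theta$.

For fixed $(s,y)$ we have $\nabla\theta(s,y)=\lim_n\nabla\psi_n(\nu_ns,x_n+\nu_ny)$. By (a), the functions
$\psi_n(\nu_ns,\cdot)$ converge uniformly to $\psi^f(0,\cdot)$, and their semiconcavity constants are
bounded. Thus $\nabla\theta(s,y)$ belongs to the superdifferential of $\psi^f(0,\cdot)$ at $x_0$
(Section \ref{A1}). This set lies in a ball of radius $r(\psi^f(0))$. Proposition \ref{liouville} now gives
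(c).

\smallskip
{\bf Step 4:} (Lower bound in the viscous layer.) Let $x_0$ attain the maximum which defines
$r=r(\psi^f(0))$. On $[0,1]$ we have $\phi_n=\psi_n-\Xi_n$. Solve
$\dot\gamma_n=\nabla\phi_n(t,\gamma_n)$ with $\gamma_n(0)=x_0$. By \eqref{HJ},
\[
\frac d{dt}\phi_n(t,\gamma_n)=-\tfrac12|\nabla\psi_n|^2+\nu_n\Delta\psi_n+|\nabla\phi_n|^2
\ge\tfrac12|\dot\gamma_n|^2-D_n(t)-C_M\eta_n .
\]
Take a subsequence along which $\int_0^\tau D_n$ tends to its lower limit, denoted by $\tau L$, and along
which $(\gamma_n(\tau)-x_0)/\tau$ tends to some $v$. Then $|v|\le C_M$. Integration, Jensen's inequality
and (a) give
\[
\psi^f(\tau,x_0+\tau v)-\psi^f(0,x_0)\ge\tfrac\tau2|v|^2-\tau L .
\]
By the choice of $x_0$, the superdifferential of $\psi^f(0,\cdot)$ at $x_0$ contains a vector $q$ with
$|q-v|\ge r$. Use \eqref{LO} on $[0,\tau]$, where $f=0$, with the straight line of velocity $q$. Together
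with \eqref{super}, this gives
\begin{align*}
\psi^f(\tau,x_0+\tau v)&\le\psi^f\big(0,x_0+\tau(v-q)\big)+\tfrac\tau2|q|^2\\
&\le\psi^f(0,x_0)+\tau\,q\cdot v-\tfrac\tau2|q|^2+C_M\tau^2 .
\end{align*}
Comparing the two bounds, we obtain $L\ge\frac12|v-q|^2-C_M\tau\ge\frac12r^2-C_M\tau$.
\end{proof}

\begin{proposition}\label{compact}
The set $K_M=\{\nabla\psi^f(0):f\in S_M\}$ is compact in $\mathcal X$ and equals $\{V\le M\}$.
\end{proposition}

\begin{proof}
Let $f_n\in S_M$ converge weakly to $f$. By Theorem \ref{entire} we can choose $T_n\ge n$, and then
$\nu_n\le1/n$, with the following property. The viscous solution $\psi_n$ driven by $\int_0^tf_n$ and
started from a constant at time $-T_n$ satisfies $\osc(\psi_n(0)-\psi^{f_n}(0))\le1/n$. These solutions form
an $M$-sequence, so $\psi^{f_n}(0)\to\psi^f(0)$ uniformly. By \eqref{invbound} and Section \ref{A1}, the
gradients converge in $\mathcal X$.

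Since $S_M$ is weakly sequentially compact, $K_M$ is compact. The same continuity and the weak lower
semicontinuity of $J$ show that the infimum defining $V$ is attained whenever it is finite. Hence
$K_M=\{V\le M\}$.
\end{proof}

The next lemma converts statements on $M$-sequences into probability estimates. In it, $\mathcal A_\nu$
denotes a Borel set of velocity fields on $[0,1]\times\TT^d$, which may depend on $\nu$.

\begin{lemma}\label{transfer}
{\rm (U)} Suppose that every $M$-sequence satisfies $\nabla\psi_n\notin\mathcal A_{\nu_n}$ for all large
$n$. Then
\[
\limsup_{\nu,\e\to0}\e\log\PP(u^{\nu,\e}\in\mathcal A_\nu)\le-M .
\]
{\rm (L)} Let $f\in L^2(\RR;H_0)$. Suppose that every $J(f)$-sequence with $f_n=f$ satisfies
$\nabla\psi_n\in\mathcal A_{\nu_n}$ for all large $n$. Then
\[
\liminf_{\nu,\e\to0}\e\log\PP(u^{\nu,\e}\in\mathcal A_\nu)\ge-J(f).
\]
\end{lemma}

\begin{proof}
(U) Let $U_n\subset C([-n,1];C^5)$ be the open $1/n$-neighborhood of the set of paths $\int_0^tf$ with
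$f\in S_M$. There is an $n$ such that no solution on $[-n,1]$, with viscosity $\nu\le1/n$ and driving path
in $U_n$, has its gradient in $\mathcal A_\nu$. Otherwise we could choose a counterexample for each $n$ and
extract an $M$-sequence which contradicts the hypothesis. For this $n$ and all $\nu\le1/n$,
\[
\PP(u^{\nu,\e}\in\mathcal A_\nu)\le\PP(\sqrt\e\,W\notin U_n).
\]
Schilder's theorem (Section \ref{A3}) concludes the proof.

(L) In the same way, there is an $n$ such that $u^{\nu,\e}\in\mathcal A_\nu$ whenever $\nu\le1/n$ and
$\sqrt\e\,W$ lies in the open ball of radius $1/n$ about $\int_0^tf$ in $C([-n,1];C^5)$. Apply Schilder's
lower bound to this ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{LDP}]
The level sets are compact by Proposition \ref{compact}. If $M<\inf_FV$, then $K_M\cap F=\emptyset$. By
Proposition \ref{conv}(a), (U) applies to the event $\{u(0)\in F\}$. If $\nabla\psi^f(0)\in O$, then (L)
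applies to the event $\{u(0)\in O\}$ for the same reason.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tails}]
Put $\tilde\nu=\nu/\lambda$ and $\e=\lambda^{-3}$. Both tend to $0$ as $\lambda\to\infty$, uniformly in
$\nu\le1$. By \eqref{scaling}, the three probabilities in the theorem are those of the events
\begin{equation}\label{events}
|\nabla\tilde\psi(0,x)|>1,\qquad\sigma_{\max}(\nabla^2\tilde\psi(0,x))>1,\qquad
-\tilde\nu\Delta\tilde\psi(0,x)>\tfrac12,
\end{equation}
where $\tilde\psi=\psi^{\tilde\nu,\e}$.

\smallskip
{\bf Step 1:} (Upper bounds.) Consider an $M$-sequence.
\begin{itemize}
\item If $M<\kappa_0$, then $\Lip\psi^f(0)<1$. By Proposition \ref{conv}(a) and Section \ref{A1},
$\Lip\psi_n(0)<1$ for large $n$.
\item If $M<\frac2{3B}$, then $\Lambda(\psi_n(0))<1$ for large $n$, by Proposition \ref{conv}(b).
\item If $M<\kappa_-$, then $r(\psi^f(0))<1$. By Proposition \ref{conv}(c), $D_n(0)<\frac12$ for large $n$.
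\end{itemize}
We apply (U) and return to the original variables. With $\psi=\psi^{\nu,1}(0)$, $a=\lambda^2/(2\nu)$ and
$E=\{\min_y\Delta\psi(y)<-a\}$, we obtain
\begin{equation}\label{supbounds}
\begin{gathered}
\PP(\Lip\psi>\lambda)\le e^{-(\kappa_0+o(1))\lambda^3},\qquad
\PP(\Lambda(\psi)>\lambda)\le e^{-(\frac2{3B}+o(1))\lambda^3},\\
\PP(E)\le e^{-(\kappa_-+o(1))\lambda^3}.
\end{gathered}
\end{equation}
This proves the upper bounds in \eqref{t1} and \eqref{t2}. It also shows that every moment of
$\Lambda(\psi)$ is bounded uniformly in $\nu$.

The function $\Delta\psi$ has mean zero and is at most $d\Lambda(\psi)$. So the spatial mean of its negative
part is at most $d\Lambda(\psi)$. Translation invariance and the inequalities of Markov and H\"older give,
for every $\vartheta\in(0,1)$,
\begin{equation}\label{markov}
\PP(\Delta\psi(x)<-a)\le\frac da\,\EE\big[\Lambda(\psi)1_E\big]
\le C(\vartheta)\,\frac\nu{\lambda^2}\,\PP(E)^\vartheta .
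\end{equation}
Since $\vartheta$ is arbitrary, the upper bound in \eqref{t3} follows.

\smallskip
{\bf Step 2:} (Lower bounds in \eqref{t1} and \eqref{t2}.) By stationarity in space, the probability of each
event in \eqref{events} is the expected fraction of $\TT^d$ on which the corresponding inequality holds. Fix
$\delta>0$. In the rest of the proof, $c>0$ depends on the chosen control $f$, but not on the
$J(f)$-sequence with $f_n=f$ under consideration.

Choose $f$ with $J(f)\le\kappa_0+\delta$ and $\Lip\psi^f(0)>1$. The set $\{|\nabla\psi^f(0)|>1\}$ has positive
measure. By Proposition \ref{conv}(a) and Fatou's lemma, the set $\{|\nabla\psi_n(0)|>1\}$ has measure at
least $c$ for large $n$. Applying (L) to this property gives the lower bound in \eqref{t1}.

Next, Theorem \ref{constants} provides $f$ with $J(f)\le\frac2{3B}+\delta$ and $\Lambda(\psi^f(0))>1$. There
are a unit vector $e$ and a smooth function $\zeta\ge0$ of integral one such that
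$\int\psi^f(0)\,\zeta_{ee}>1$. Let $E_n=\{y:\sigma_{\max}(\nabla^2\psi_n(0,y))>1\}$. By \eqref{m1},
\[
\int\psi_n(0)\,\zeta_{ee}=\int\zeta\,(\psi_n(0))_{ee}\le1+C_{J(f)}\|\zeta\|_\infty|E_n| .
\]
Hence $|E_n|\ge c$ for large $n$, and (L) gives the lower bound in \eqref{t2}.

\smallskip
{\bf Step 3:} (Lower bound in \eqref{t3}.) Choose $f$, vanishing for $t>0$, with $J(f)\le\kappa_-+\delta$ and
$r(\psi^f(0))>1$. By Proposition \ref{conv}(d), there are $\tau,\delta'>0$, depending only on $f$, such that
\[
\frac1\tau\int_0^\tau D_n(t)\,dt\ge\tfrac12+2\delta'\qquad\text{for large }n .
\]
Proposition \ref{deriv} bounds $D_n$. Therefore $D_n(t)>\frac12+\delta'$ on a set of times of measure at least
$c$. By the bound on third derivatives in the same proposition, at each such time
$-\nu_n\Delta\psi_n>\frac12$ on a ball of radius $c\nu_n$. Thus
\[
\big|\{(t,y)\in[0,1]\times\TT^d:\ -\nu_n\Delta\psi_n(t,y)>\tfrac12\}\big|\ge c\,\nu_n^d
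\qquad\text{for large }n.
\]
Apply (L) to this property and use stationarity in time and space. The last event in \eqref{events} then has
probability at least $c\,\tilde\nu^d\,e^{-(\kappa_-+2\delta)/\e}$ for large $\lambda$. As
$\tilde\nu^d=\nu^d\lambda^{-d}$ and $\delta$ is arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) By \eqref{invbound} and Section \ref{A1}, $r$ is upper semicontinuous on each compact set $K_M$. Hence the
infimum $\kappa_-$ is attained. For the same reason, the infimum $\kappa'$ of $V$ over the fields with
$r\ge1$ at distance at least $\delta$ from $\mathcal I$ is larger than $\kappa_-$.

Let $\kappa_-<M<\kappa'$. By Proposition \ref{conv}(a),(c) and (U), the intersection of the two events in (i)
has probability at most $e^{-(M+o(1))\lambda^3}$. Divide by the lower bound in \eqref{t3}.

(ii) Let $Y=2\nu\max(-u_x(x),0)$. By \eqref{t3},
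$\nu^{-1}\PP(Y>y)=\exp(-(\kappa_-+o(1))y^{3/2})$ as $y\to\infty$, uniformly in $\nu$. The first inequality in
\eqref{markov} gives $\nu^{-1}\PP(Y>y)\le C/y$ for all $y>0$. Laplace's method, applied to
$\EE Y^n=n\int_0^\infty y^{n-1}\PP(Y>y)\,dy$, now yields
\[
(\nu^{-1}\EE Y^n)^{1/n}\sim\Big(\frac{2n}{3e\kappa_-}\Big)^{2/3}.
\]
By \eqref{supbounds}, the corresponding quantity for the positive part of $u_x$ is $O(n^{1/3})$, which is
negligible.
\end{proof}

\section{Appendix}

\subsection{Semiconcave functions}\label{A1}
We refer to \cite[Chapters 1--3]{CS}. If $\Lambda(\psi)<\infty$, then $\psi-\frac12\Lambda(\psi)|x|^2$ is
concave on $\RR^d$. Each set $\partial^+\psi(x)$ is nonempty, compact and convex, and $q\in\partial^+\psi(x)$
if and only if
\begin{equation}\label{super}
\psi(x+z)\le\psi(x)+q\cdot z+\tfrac12\Lambda(\psi)|z|^2\qquad\text{for all }z\in\RR^d .
\end{equation}
The number $\Lip\psi$ is the largest norm of such a vector $q$. Taking for $z$ the periods $\pm2\pi e_i$ gives
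$|q_i|\le\pi\Lambda(\psi)$, and \eqref{basic} follows.

Suppose that $\psi_n\to\psi$ uniformly and that $\sup_n\Lambda(\psi_n)<\infty$. If $x_n\to x$ and
$q_n\in\partial^+\psi_n(x_n)$, then by \eqref{super} every limit point of $(q_n)$ belongs to
$\partial^+\psi(x)$. Consequently $\nabla\psi_n\to\nabla\psi$ almost everywhere and in every $L^p$ with
$p<\infty$. Moreover $\limsup\Lip\psi_n\le\Lip\psi$ and $\limsup r(\psi_n)\le r(\psi)$. The same property shows
that the maximum over $x$ in the definition of $r$ is attained.

\subsection{Viscosity solutions and minimizers}\label{A2}
The Hamiltonian $H(t,x,q)=\frac12|q+\nabla\Phi(t,x)|^2$ is continuous. It satisfies
$|H(t,x,q)-H(t,y,q)|\le C(1+|q|)|x-y|$, with $C$ depending on $\Phi$ and locally bounded in $t$. Hence the
Cauchy problem for \eqref{HJ} with $\nu=0$ and continuous data has a unique viscosity solution, the comparison
principle holds, and the viscous solutions converge to it. More generally, if $\nu_n\to0$ and $\Phi_n\to\Phi$
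in $C^2$ locally uniformly in time, then locally uniform limits of solutions are viscosity solutions; see
\cite{CIL}.

For $\Phi(t)=\int_0^tf$ the solution is given by the Lax--Oleinik formula
\begin{equation}\label{LO}
\psi(t,x)=\min_{\gamma(t)=x}\Big\{\psi(s,\gamma(s))
+\int_s^t\Big(\tfrac12|\dot\gamma|^2+f(\tau,\gamma)\Big)d\tau\Big\},\qquad s<t .
\end{equation}
This is classical for continuous $f$, and it extends to $f\in L^2(\RR;H_0)$ by approximation. We use the
following standard properties of minimizers \cite{CS,EKMS2}.
\begin{itemize}
\item They are $C^1$ and solve $\ddot\gamma=\nabla f(\tau,\gamma)$.
\item Their final velocities belong to the superdifferential of $\psi(t,\cdot)$ at $x$. For $d=1$, both
endpoints of this interval are final velocities of minimizers.
\item Two distinct minimizers do not meet at a time in $(s,t)$. Indeed, a concatenation at a meeting point
would again be a minimizer, hence $C^1$, and the two curves would coincide by uniqueness for the differential
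equation.
\end{itemize}

\subsection{Schilder's theorem}\label{A3}
For each $T>0$, $W$ is a centered Gaussian element of the separable Banach space $C([-T,1];C^5(\TT^d))$. By
\cite[Section 3.4]{DeS}, $\sqrt\e\,W$ satisfies a large deviation principle in this space with speed $1/\e$. The
rate function equals $\frac12\int_{-T}^1|f|_0^2$ at a path of the form $\int_0^tf$ with $f\in L^2(-T,1;H_0)$, and
is infinite at all other paths.

\begin{thebibliography}{99}

\bibitem{BFKL} E. Balkovsky, G. Falkovich, I. Kolokolov, V. Lebedev, Intermittency of Burgers' turbulence,
Phys. Rev. Lett. 78 (1997), 1452--1455.

\bibitem{BK} J. Bec, K. Khanin, Burgers turbulence, Phys. Rep. 447 (2007), 1--66.

\bibitem{BM} H. Bessaih, A. Millet, Large deviations and the zero viscosity limit for 2D stochastic
Navier--Stokes equations with free boundary, SIAM J. Math. Anal. 44 (2012), 1861--1893.

\bibitem{Bog} I. A. Bogaevsky, Matter evolution in Burgulence, arXiv:math-ph/0407073.

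\bibitem{Bo1} A. Boritchev, Sharp estimates for turbulence in white-forced generalised Burgers equation,
Geom. Funct. Anal. 23 (2013), 1730--1771.

\bibitem{Bo2} A. Boritchev, Multidimensional potential Burgers turbulence, Comm. Math. Phys. 342 (2016),
441--489.

\bibitem{BoK} A. Boritchev, S. Kuksin, One-Dimensional Turbulence and the Stochastic Burgers Equation,
Amer. Math. Soc., 2021.

\bibitem{BC} Z. Brze\'zniak, S. Cerrai, Large deviations principle for the invariant measures of the 2D
stochastic Navier--Stokes equations on a torus, J. Funct. Anal. 273 (2017), 1891--1930.

\bibitem{BL} F. Butori, E. Luongo, Large deviations principle for the inviscid limit of fluid dynamic systems
in 2D bounded domains, Electron. J. Probab. 29 (2024).

\bibitem{CS} P. Cannarsa, C. Sinestrari, Semiconcave Functions, Hamilton--Jacobi Equations, and Optimal
Control, Birkh\"auser, 2004.

\bibitem{ChS} A. I. Chernykh, M. G. Stepanov, Large negative velocity gradients in Burgers turbulence,
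Phys. Rev. E 64 (2001), 026306.

\bibitem{CIL} M. G. Crandall, H. Ishii, P.-L. Lions, User's guide to viscosity solutions of second order
partial differential equations, Bull. Amer. Math. Soc. 27 (1992), 1--67.

\bibitem{DeS} J.-D. Deuschel, D. W. Stroock, Large Deviations, Academic Press, 1989.

\bibitem{DS} J. I. D\'iaz, J. E. Sa\'a, Existence et unicit\'e de solutions positives pour certaines
\'equations elliptiques quasilin\'eaires, C. R. Acad. Sci. Paris S\'er. I 305 (1987), 521--524.

\bibitem{DWZZ} Z. Dong, J.-L. Wu, R. Zhang, T. Zhang, Large deviation principles for first-order scalar
conservation laws with stochastic forcing, Ann. Appl. Probab. 30 (2020), 324--367.

\bibitem{EKMS1} W. E, K. Khanin, A. Mazel, Ya. Sinai, Probability distribution functions for the random forced
Burgers equation, Phys. Rev. Lett. 78 (1997), 1904--1907.

\bibitem{EKMS2} W. E, K. Khanin, A. Mazel, Ya. Sinai, Invariant measures for Burgers equation with stochastic
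forcing, Ann. of Math. 151 (2000), 877--960.

\bibitem{EV} W. E, E. Vanden Eijnden, Statistical theory for the stochastic Burgers equation in the inviscid
limit, Comm. Pure Appl. Math. 53 (2000), 852--901.

\bibitem{FW} M. I. Freidlin, A. D. Wentzell, Random Perturbations of Dynamical Systems, third edition,
Springer, 2012.

\bibitem{GIKP} D. Gomes, R. Iturriaga, K. Khanin, P. Padilla, Viscosity limit of stationary distributions for
the random forced Burgers equation, Mosc. Math. J. 5 (2005), 613--631.

\bibitem{Go} T. Gotoh, Probability density functions in steady-state Burgers turbulence, Phys. Fluids 11
(1999), 2143--2148.

\bibitem{GGSV} T. Grafke, R. Grauer, T. Sch\"afer, E. Vanden-Eijnden, Relevance of instantons in Burgers
turbulence, EPL 109 (2015), 34003.

\bibitem{GM} V. Gurarie, A. Migdal, Instantons in the Burgers equation, Phys. Rev. E 54 (1996), 4908--4914.

\bibitem{KS} K. Khanin, A. Sobolevski, On dynamics of Lagrangian trajectories for Hamilton--Jacobi equations,
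Arch. Ration. Mech. Anal. 219 (2016), 861--885.

\bibitem{Ma} M. Mariani, Large deviations principles for stochastic scalar conservation laws, Probab. Theory
Related Fields 147 (2010), 607--648.

\bibitem{Po} A. M. Polyakov, Turbulence without pressure, Phys. Rev. E 52 (1995), 6183--6188.

\bibitem{Si} Ya. G. Sinai, Two results concerning asymptotic behavior of solutions of the Burgers equation with
force, J. Stat. Phys. 64 (1991), 1--12.

\end{thebibliography}
\end{document}
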